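\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\CalA}{{\mathcal A}}
\newcommand{\CalH}{{\mathcal H}}
\newcommand{\SL}{\mathrm{SL}(2,\R)}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\spec}{\operatorname{spec}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}{Remark}

\begin{document}

\title[Lebesgue Decomposition of the Density of States]{Entropy, the Lyapunov Exponent and the Lebesgue Decomposition of the Density of States}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider Schr\"odinger operators on $\Z$ whose potentials are independent, identically distributed and take finitely many values. Let $h$ be the entropy of the single-site distribution and $\gamma$ the Lyapunov exponent. We prove that the density of states measure is absolutely continuous on $\{\gamma<h\}$ and singular on $\{\gamma\ge h\}$.

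This holds at every strength of the disorder, with no arithmetic condition and no exceptional parameters. In particular, for the Anderson-Bernoulli model with values $\pm1$, the density of states is absolutely continuous near the center of the spectrum and singular near its edges.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the density of states of one-dimensional Schr\"odinger operators whose potentials take finitely many values.

Let $\CalA\subset\R$ be a finite set with at least two elements and let $\PP$ be a shift-ergodic probability measure on $\CalA^\Z$. Every $\omega\in\CalA^\Z$ defines an operator on $\ell^2(\Z)$ by
$$(H_\omega u)(n)=u(n+1)+u(n-1)+\omega_n u(n).$$
The density of states measure $N$ is the $\PP$-average of the spectral measure of $H_\omega$ and $\delta_0$. It has no atoms, and its support is the almost sure spectrum. The Lyapunov exponent $\gamma(E)$ is the almost sure exponential growth rate of the transfer matrices at energy $E$.

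By a theorem of Kotani \cite{Ko}, almost surely $H_\omega$ has no absolutely continuous spectrum unless the potentials are periodic. An average of singular measures need not be singular, however. One is thus led to ask when, and at which energies, $N$ is singular. This question has been approached from three sides.

\smallskip

The first concerns potentials of low complexity. Damanik and Lenz \cite{DL} proved that over a minimal aperiodic subshift satisfying Boshernitzan's condition, the spectrum has Lebesgue measure zero. Then $N$ is singular. Avila, Damanik and Zhang \cite{ADZ} showed that zero-measure spectrum can fail for other minimal subshifts. They proposed singularity of $N$ as a weaker substitute and proved it under polynomial complexity and transitivity assumptions.

\smallskip

The second concerns independent potentials at strong disorder. The basic example is the Anderson-Bernoulli model, in which the $\omega_n$ are independent and equal to $\pm\lambda$ with probability $1/2$ each. Here $N$ is H\"older continuous \cite{LP}. By an argument of Halperin, made rigorous by Simon and Taylor \cite{ST}, the H\"older exponent tends to zero as $\lambda\to\infty$. For large $\lambda$, Carmona, Klein and Martinelli \cite{CKM} found a singular component of $N$, and Martinelli and Micheli \cite{MM} proved that $N$ is purely singular.

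\smallskip

The third concerns the same model at weak disorder, where $N$ is expected to be absolutely continuous. Bourgain \cite{Bou1} and Hart and Vir\'ag \cite{HV} showed that, away from a few special energies, the H\"older exponent tends to one as $\lambda\to0$. Using expansion in $\SL$, Bourgain \cite{Bou2} obtained a smooth density away from the spectral edges for a class of small algebraic $\lambda$.

\smallskip

We answer the question completely for independent potentials. From now on, $\PP=p^{\Z}$, where $p$ is a probability vector on $\CalA$ with positive entries, and
$$h:=-\sum_{a\in\CalA}p(a)\log p(a).$$

\begin{theorem}\label{main}
The restriction of $N$ to $\{E:\gamma(E)<h\}$ is absolutely continuous. The restriction of $N$ to $\{E:\gamma(E)\ge h\}$ is singular.
\end{theorem}

The threshold is easy to explain. An eigenvalue whose eigenfunction lives near the origin is determined up to $e^{-2\gamma l}$ by the $2l$ nearest letters, and these form one of about $e^{2hl}$ typical words. If $\gamma>h$, the resulting intervals have small total length. This is the mechanism behind the known results at strong disorder. The content of Theorem \ref{main} is that this count is the only obstruction to absolute continuity, for every alphabet, and that the critical set belongs to the singular side.

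The proof of absolute continuity has two steps. First we show that for $N$-almost every $E$ with $\gamma(E)<h$, the distribution of the Weyl function of a half-line has dimension greater than $1/2$. Then we show that on small scales $N$ is an average of convolutions of two such distributions, one from each half-line, scaled by random factors. A spectral gap theorem of Li \cite{Li} shows that these factors are spread out well enough for Kaufman's proof \cite{Ka} of Marstrand's projection theorem to apply. Equidistribution of scaling ratios was used to compute dimensions of sums by Peres and Shmerkin \cite{PS} and Hochman and Shmerkin \cite{HSh}. For absolute continuity of convolutions of dynamically defined measures, see \cite{DGS} and the recent preprint \cite{ARW}.

\smallskip

Elementary bounds on $\gamma$ turn Theorem \ref{main} into explicit statements. The following one exhibits a transition inside the spectrum of a single model.

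\begin{theorem}\label{Bernoulli}
Let $\CalA=\{-\lambda,\lambda\}$ with $\lambda>0$ and $p=(\frac12,\frac12)$.
\\[1mm]
{\rm (a)} $N$ is absolutely continuous on $\{E:\frac35E^2+\lambda^2<\frac{15}4\}$. This set contains the spectrum if $\lambda\le0.43$.
\\[1mm]
{\rm (b)} If $\lambda\ge1$, then $N$ is singular near the spectral edges $\pm(2+\lambda)$.
\\[1mm]
In particular, for $1\le\lambda<\sqrt{15}/2$, both the absolutely continuous part and the singular continuous part of $N$ are nonzero.
\end{theorem}

\begin{remark}{\rm We prove nothing about boundedness or smoothness of the density. In particular, the conjecture that it becomes arbitrarily smooth as $\lambda\to0$ is not settled here.}
\end{remark}

The first step of the proof gives a result on random matrix products. Let $\nu_E$ be the Furstenberg measure at energy $E$; see Section \ref{Prelim}.

\begin{theorem}\label{dimension}
For all $E\in\R$ outside a set of Hausdorff dimension zero,
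$$\dim\nu_E=\min\Big\{1,\frac{h}{2\gamma(E)}\Big\}.$$
\end{theorem}

Hochman and Solomyak \cite{HS} proved this formula for free systems of matrices whose products are exponentially separated. Separation holds for algebraic matrices, but these account for only countably many energies, which $N$ does not see. We prove separation for most words only, and show that this suffices. The use of high derivatives in a parameter goes back to Hochman \cite{Ho}. The difficulty here is that the Weyl functions are not analytic on the spectrum.

\medskip

Section \ref{Prelim} fixes notation and lists the results we quote. Separation of words is proved in Section \ref{Separation} and Theorem \ref{dimension} in Section \ref{Dimension}. Section \ref{Freezing} relates $N$ to random products at fixed energies. The two halves of Theorem \ref{main} are proved in Sections \ref{AC} and \ref{Singular}, and Theorem \ref{Bernoulli} in Section \ref{Application}.

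\section{Transfer Matrices and Random Products}\label{Prelim}

In this section, we introduce the objects used throughout and state the known results on which we rely.

\medskip

For a word $w=w_1\ldots w_l$ over $\CalA$, set $|w|=l$ and $p(w)=\prod p(w_j)$. A \emph{random word} of length $l$ has distribution $p(\cdot)$. Let $H_w$ be the $l\times l$ Schr\"odinger matrix with potential $w$, and put
$$B_a=\begin{pmatrix}0&1\\-1&a-z\end{pmatrix},\qquad B_w=B_{w_1}\cdots B_{w_l}.$$
The energy $z$ is suppressed from this notation. For $z=E\in\R$, the norm of $B_w$ is that of the usual transfer matrix across $w$.

We identify the projective line with $\T=\R/2\pi\Z$ via $e_x=(\sin\frac x2,\cos\frac x2)^T$. A matrix $B\in\SL$ acts on $\T$ with derivative $B'(x)=\|Be_x\|^{-2}$. Hence, with $\kappa=\|B\|/\|Be_x\|$,
\begin{equation}\label{distortion}
|B(x+t)-B(x)-B'(x)t|\le C\kappa\, t^2B'(x)\qquad\mbox{if }\kappa|t|\le1.
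\end{equation}
In the coordinate $e^{ix}$, the action extends to an automorphism $\hat B$ of the unit disc. We have $|\hat B'(0)|\asymp\|B\|^{-2}$ and
\begin{equation}\label{moebius}
|\hat B(\zeta)-\hat B(\zeta')|^2=|\zeta-\zeta'|^2\,|\hat B'(\zeta)|\,|\hat B'(\zeta')|.
\end{equation}

Let $P_w(z)=\det(H_w-z)$ and $w^-=w_2\ldots w_l$. By induction, $B_we_0=(P_{w^-},P_w)^T$. Define
$$m_w=\frac{P_{w^-}}{P_w}=\langle\delta_1,(H_w-z)^{-1}\delta_1\rangle,\qquad
\zeta_w=\frac{1+im_w}{1-im_w},\qquad Q_w=P_w-iP_{w^-}.$$
Then $Q_w$ is the characteristic polynomial of $H_w-i\langle\delta_1,\cdot\rangle\delta_1$, and its zeros lie in the open lower half-plane. The function $\zeta_w$ is a Blaschke product of degree $l$ in the upper half-plane with denominator $Q_w$. For real $E$,
$$\zeta_w(E)=e^{iB_w(0)}=\overline{Q_w(E)}/Q_w(E),\qquad |Q_w(E)|=\|B_we_0\|.$$
Since $\det B_w=1$, we have for $a\in\CalA$
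\begin{equation}\label{increment}
\zeta_{wa}-\zeta_w=\frac{2i}{Q_wQ_{wa}}.
\end{equation}

\begin{lemma}\label{resonance}
If $Q_w(z)=0$ and $0\le j<l=|w|$, then
$$\dist(z,\spec H_{w_{j+1}\ldots w_l})\le C^{j+1}|\Im z|^{1/2}.$$
\end{lemma}

\begin{proof}
Let $\varphi$ be a unit eigenvector of $H_w-i\langle\delta_1,\cdot\rangle\delta_1$ with eigenvalue $z$. Then $|z|\le C$ and $|\varphi(1)|^2=|\Im z|$. The eigenvalue equation gives $|\varphi(k)|\le C^k|\Im z|^{1/2}$. So the restriction $\tilde\varphi$ of $\varphi$ to $\{j+1,\ldots,l\}$ satisfies $\|(H_{w_{j+1}\ldots w_l}-z)\tilde\varphi\|\le C^{j+1}|\Im z|^{1/2}$. This proves the claim if $\|\tilde\varphi\|\ge1/2$. Otherwise $C^{j+1}|\Im z|^{1/2}$ is bounded below, and the claim holds after increasing $C$.
\end{proof}

For real $E$ and $a\neq a'$, the matrices $B_a^{-1}B_{a'}$ and $B_{a'}B_a^{-1}$ are unipotent with different fixed lines. Thus the $B_a$ generate a Zariski dense subgroup of $\SL$, and the following results apply.

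\begin{prop}\label{products}
Fix $E\in\R$ and let $w$ be a random word of length $l$. Then $\gamma=\gamma(E)>0$, and there are $C,c,t>0$, independent of $l$, such that the following holds.
\\[1mm]
{\rm (a)} For all unit vectors $e$, all $B\in\SL$ and $0\le s\le l$,
\begin{gather}
\PP\big(|\log\|B_we\|-\gamma l|>s\big)\le Ce^{-cs^2/l},\label{LD}\\
\PP\big(\|B_we\|<e^{-s}\|B_w\|\big)+\PP\big(\|BB_we\|<e^{-s}\|B\|\|B_we\|\big)\le Ce^{-cs},\label{angle}\\
\EE\|B_we\|^{-t}\le Ce^{-cl}.\label{negative}
\end{gather}
{\rm (b)} As $l\to\infty$, the variable $l^{-1/2}\big(\log|Q_w(E)|+\log p(w)-(\gamma-h)l\big)$ converges in law to a centered Gaussian of positive variance.
\\[1mm]
{\rm (c)} There is a unique probability measure $\nu=\nu_E$ on $\T$ with $\nu=\sum_ap(a)B_a\nu$. It has no atoms and is the law of $X(\omega)=\lim_lB_{\omega_1\ldots\omega_l}(0)$. It is exact dimensional, and
$$\dim\nu=\frac{h_F}{2\gamma},\qquad h_F:=\sum_ap(a)\int\log\frac{dB_a\nu}{d\nu}\,dB_a\nu\le h.$$
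{\rm (d)} For all $x\in\T$, all Lipschitz $f:\T\to\C$ and all real $\beta$ with $|\beta|\ge C$,
$$\big|\EE\big[\|B_we_x\|^{i\beta}f(B_w(x))\big]\big|\le C|\beta|e^{-cl}\big(\|f\|_\infty+\operatorname{Lip}f\big).$$
\end{prop}

Part (a) is classical work of Furstenberg, Le Page and Guivarc'h; see \cite[Part A, Chapters V and VI]{BL} and \cite[Chapter 14]{BQ}. Part (b) is the central limit theorem for the matrices $p(a)B_a$; see \cite{BL,BQ2}. The dimension formula in (c) is due to Ledrappier \cite{Le}, and exact dimensionality to Hochman and Solomyak \cite{HS}. Part (d) is a special case of the spectral gap theorem of \cite{Li}.

\begin{prop}[\cite{LP,CKM}]\label{Wegner}
The function $\gamma$ is continuous, and there is $\alpha\in(0,1)$ with $N(J)\le C|J|^\alpha$ for all intervals $J$. For every $\beta\in(0,1)$ and every compact interval, there is $c>0$ such that
$$\PP\big(\dist(E,\spec H_w)\le e^{-l^\beta}\big)\le e^{-cl^\beta}$$
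for all $E$ in this interval and random words $w$ of sufficiently large length $l$.
\end{prop}

The quantity $\sup_e\EE\|B_we\|^{-t}$ is submultiplicative in $l$ and continuous in $E$. If it is less than one, it remains so for smaller $t>0$. Hence \eqref{negative} holds uniformly on compact sets of energies. Moreover, $|Q_w(E+iy)|\ge|Q_w(E)|$ for $y\ge0$. So \eqref{increment} and $|\zeta_w|\le1$ give
\begin{equation}\label{contraction}
\EE|\zeta_{\omega_1\ldots\omega_{l'}}(z)-\zeta_{\omega_1\ldots\omega_l}(z)|\le Ce^{-cl}\qquad(l'\ge l),
\end{equation}
uniformly for $\Im z\ge0$ and bounded $\Re z$. No uniformity in $E$ will be assumed for the other constants in Proposition \ref{products}.

\section{Separation of Words at Diophantine Energies}\label{Separation}

In this section, we show that at nearly every energy, typical words with different first letters have exponentially separated Weyl functions. Here and in the next section, constants may depend on $E$.

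\medskip

Uniformly in $w$, we have $m_w(z)=-z^{-1}-w_1z^{-2}+O(|z|^{-3})$ as $z\to\infty$. Hence there are $c_0>0$ and $z_0$ with $\Im z_0\ge2$ such that
\begin{equation}\label{firstletter}
|\zeta_w(z_0)-\zeta_{w'}(z_0)|\ge c_0\qquad\mbox{whenever }w_1\ne w_1'.
\end{equation}

\begin{definition}
An energy $E\in\R$ is called Diophantine if there is $C$ such that $|E-z|\ge e^{-Cl}$ whenever $l\ge1$ and $z$ is a zero of $\zeta_w-\zeta_{w'}$ for some $w,w'\in\CalA^l$ with $w_1\ne w_1'$.
\end{definition}

For each $l$ there are at most $2l|\CalA|^{2l}$ such zeros. Since $\sum_l l|\CalA|^{2l}e^{-sCl}\to0$ as $C\to\infty$ for every $s>0$, the non-Diophantine energies form a set of Hausdorff dimension zero. By Proposition \ref{Wegner}, this set is $N$-null.

\begin{prop}\label{separate}
Let $E$ be Diophantine and $\varepsilon>0$. There are $C$, $\ell$ and sets $G_l\subset\CalA^l$, $l\ge\ell$, of probability at least $1-\varepsilon$ such that
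$$|\zeta_w(E)-\zeta_{w'}(E)|\ge e^{-Cl}\qquad\mbox{for all }w,w'\in G_l\mbox{ with }w_1\ne w_1'.$$
\end{prop}

\begin{proof}
Let $\ell$ be large and put $\beta=\alpha/8$, $y=\ell^{-1/2}$ and $q=\lceil\ell^{1-2\beta}\rceil$. Let $S$ be the segment $[E-y,E+y]+iy$, and write $w|k=w_1\ldots w_k$. We let $G_l$ consist of the words $w$ with the following two properties.
\begin{itemize}
\item[(I)] $|Q_{w|k}(z)|\ge e^{\gamma k/2}$ whenever $\ell\le k\le l$ and $|z-E|\le e^{-k^\beta}$.
\item[(II)] With $u=w|\ell$, we have $|P_u(z)|+|P_{u^-}(z)|\le\exp(\ell^{1-3\beta})|Q_u(z')|$ whenever $|z-E|\le4y$ and $z'\in S$.
\end{itemize}

{\it Step 1. The probability of $G_l$ tends to one as $\ell\to\infty$, uniformly in $l$.}

Apply \eqref{LD}, Proposition \ref{Wegner} with exponent $\beta/2$, and Lemma \ref{resonance} with $j=0$. Outside an event whose probability is summable in $k$, we have $|Q_{w|k}(E)|\ge2e^{\gamma k/2}$, and $Q_{w|k}$ has no zero within $c\exp(-2k^{\beta/2})$ of $E$. Factoring $Q_{w|k}$ gives (I).

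If a polynomial $P$ has only real roots $t_j$, then for $z,z'$ as in (II),
$$|P(z)|\le|P(z')|\exp\Big(C\sum_j\frac{y}{y+|E-t_j|}\Big).$$
The expected number of eigenvalues of $H_u$ in an interval $J$ is at most $\ell N(J)+C$, as one sees by cutting a long box into boxes of length $\ell$. Thus, for $P=P_u$ and $P=P_{u^-}$, the sum has expectation at most $C(\ell y^\alpha+1)\le C\ell^{1-4\beta}$. In the upper half-plane, $|Q_u|^2\ge|P_u|^2+|P_{u^-}|^2$ because $\Im m_u>0$. So (II) follows from Markov's inequality.

\smallskip

Now let $w,w'\in G_l$ have different first letters and put $g=\zeta_w-\zeta_{w'}$. For $f$ analytic near $E$, define the submultiplicative seminorm
$$[f]=\sum_{j=0}^q\frac{|f^{(j)}(E)|}{j!}(2y)^j.$$

{\it Step 2. If $\ell$ is large, then $[g]\ge\frac12e^{-q}$.}

Let $u=w|\ell$, $u'=w'|\ell$ and $f=\zeta_u-\zeta_{u'}$. The function $\log|f/2|$ is subharmonic and nonpositive on $\{\Im z>y\}$, and $S$ has harmonic measure at least $cy$ seen from $z_0$. By \eqref{firstletter}, there is $z'\in S$ with $|f(z')|\ge e^{-C\sqrt\ell}$. Put
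$$R(z)=\frac{Q_u(z)Q_{u'}(z)}{Q_u(z')Q_{u'}(z')}.$$
By (II), both $R$ and $Rf$ are polynomials bounded by $M=2\exp(2\ell^{1-3\beta})$ on $|z-E|\le4y$. As $|z'-E|\le2y$, Cauchy's estimates give
$$e^{-C\sqrt\ell}\le|(Rf)(z')|\le[Rf]+2^{-q}M\le2M[f]+2^{-q}M.$$
Both $\sqrt\ell$ and $\log M$ are $o(q)$, so $[f]\ge e^{-q}$. On the other hand, \eqref{increment}, (I) and Cauchy's estimates yield
$$[\zeta_w-\zeta_u]\le\sum_{k\ge\ell}2(q+1)e^{-\gamma k+q(k+1)^\beta}\le e^{-\gamma\ell/2},$$
and the same bound holds for $w'$. This proves Step 2.

\smallskip

{\it Step 3. Conclusion.}

Fix $\ell$, and hence $q$. The rational function $g$ has at most $4l$ zeros and poles in $\C$. As $E$ is Diophantine and (I) holds, they all have distance at least $e^{-Cl}$ from $E$. Thus $|g(z)|\le C|g(E)|$ for $|z-E|\le e^{-Cl}/(8l)$, and therefore
$$\tfrac12e^{-q}\le[g]\le C(q+1)(8le^{Cl})^q|g(E)|.$$
This is the desired estimate.
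\end{proof}

\section{Dimension of the Furstenberg Measure}\label{Dimension}

In this section, we prove Theorem \ref{dimension} and then put it in a quantitative form. If $2\gamma\dim\nu<h$, there are many pairs of words with nearly equal matrices. We insert such pairs into a random sequence so that they all move $X$ by comparable amounts. This device is taken from Kittle's variance summation method \cite{Ki}.

\medskip

We use the coordinates $\Gamma(B)=(\hat B(0),\hat B'(0))\in\C^2$. If $\|B\|^2|\Gamma(\tilde B)-\Gamma(B)|$ is smaller than an absolute constant, then
\begin{equation}\label{chart}
\tilde B=\pm B\exp\xi\quad\mbox{with}\quad\|\xi\|\asymp\|B\|^2|\Gamma(\tilde B)-\Gamma(B)|.
\end{equation}
Indeed, $\hat B=\hat B(0)+\hat B'(0)\psi$, where $\psi(\zeta)=\zeta/(1+b\zeta)$ and $|b|<1$. With $g=B^{-1}\tilde B$,
$$\Gamma(\tilde B)-\Gamma(B)=\hat B'(0)\,\big(\psi(\hat g(0)),\,(\psi\circ\hat g)'(0)-1\big).$$
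The maps $\psi$ and $\psi^{-1}$ are smooth near $0$, uniformly in $b$, and $\Gamma$ embeds $\SL/\{\pm1\}$. This gives \eqref{chart}.

\begin{lemma}\label{pairs}
Let $E$ be Diophantine and suppose $2\gamma\dim\nu<h$. There is $c_1>0$ such that for every $\theta>0$ one can find $t>0$ and a coupling $(w,w')$ of two random words of the same length with
$$|\Gamma(B_w)-\Gamma(B_{w'})|\le2t,\quad
\PP\big(|\Gamma(B_w)-\Gamma(B_{w'})|\ge c_1t\big)\ge c_1,\quad
\PP\big(t\|B_w\|^2>\theta\big)\le\theta.$$
\end{lemma}

\begin{proof}
Let $d=\dim\nu$ and $\varepsilon=(h-2\gamma d)/20$. Let $w$ be a random word of large length $l$. Denote by $\CalH(t)$ the entropy of $\Gamma(B_w)$ with respect to the dyadic cubes of side $t$ in $\R^4$, with $t$ rounded to a power of two.

Write $X=B_w(\tilde X)$, where $\tilde X$ has law $\nu$ and is independent of $w$. By \eqref{moebius} and \eqref{LD}, the point $\Gamma(B_w)$ is within $e^{-2(\gamma-\varepsilon)l}$ of $(e^{iX},0)$ with probability tending to one. Since $\nu$ is exact dimensional,
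$$\CalH(e^{-2(\gamma+\varepsilon)l})\le(2\gamma d+17\varepsilon)l.$$

Next, apply Proposition \ref{separate} with a small $\varepsilon'$, and put $G_k=\emptyset$ for $k<\ell$. Set $b_j=*$ if $w_j\ldots w_l\in G_{l-j+1}$, and $b_j=w_j$ otherwise. The entropy of $(b_1,\ldots,b_l)$ is at most $\varepsilon l$ if $\varepsilon'$ is small and $l$ is large. Suppose two words $w\neq w'$ have the same sequence $(b_j)$. At their first difference we must have $b_j=*$, so Proposition \ref{separate} applies to the two suffixes starting there. Since $\|B_v\|\le C^{|v|}$ for all words $v$, it follows that $B_w(0)$ and $B_{w'}(0)$ are $e^{-Cl}$-separated. By \eqref{chart}, so are $\Gamma(B_w)$ and $\Gamma(B_{w'})$, with a larger $C$. Hence, for some $C'$,
$$\CalH(e^{-C'l})\ge(h-\varepsilon)l.$$

Thus the entropy grows by $2\varepsilon l$ over $O(l)$ dyadic scales. So there is $c>0$ such that, for every fixed integer $k\ge1$ and all large $l$, some dyadic $t\le2e^{-2(\gamma+\varepsilon)l}$ satisfies $\CalH(2^{-k}t)-\CalH(t)\ge ck$. Let $w,w'$ be conditionally independent copies given the cube of side $t$, and let $p_0$ be the probability that $|\Gamma(B_w)-\Gamma(B_{w'})|\ge2^{-k}t$. The difference $\CalH(2^{-k}t)-\CalH(t)$ is the conditional entropy, given $w'$, of the small cube containing $\Gamma(B_w)$. Therefore
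$$ck\le\log2+\log3^4+p_0\log2^{4k}.$$
For a large fixed $k$, this bounds $p_0$ from below. The last assertion of the lemma follows from \eqref{LD} on taking $l$ large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dimension}]
Let $E$ be Diophantine. In view of Proposition \ref{products}(c), it suffices to assume $2\gamma\dim\nu<h$ and to show that $\dim\nu=1$.

\smallskip

{\it Step 1. A family of points with law $\nu$.}

Let $k$ be a power of four. Take independent pairs $(w_j,w_j')$, $1\le j\le k$, from Lemma \ref{pairs}, with parameters $\theta_j$ and $t_j$. (In this proof, $w_j$ is a word.) We choose them in decreasing order of $j$, with all $\theta_j$ small and $\theta_j$ much smaller than $t_{j+1}$. Put $s_j=t_j\|B_{w_j}\|^2$. If $s_j\le\theta_j$, write $B_{w_j'}=\pm B_{w_j}\exp\xi_j$ as in \eqref{chart}; otherwise put $\xi_j=0$.

Let $0<r<t_1$. We build a sequence from left to right. For $j=1,\ldots,k$, append independent letters until the matrix of the whole word built so far first has squared norm at least $t_j/r$. Call this matrix $U_j$, append $w_j$, and put $V_j=U_jB_{w_j}$. After $w_k$, append infinitely many independent letters. If $s_j\le\theta_j$ for all $j$, then by induction
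\begin{equation}\label{stopping}
t_j/r\le\|U_j\|^2\le Ct_j/r,\qquad\|V_j\|^2\le C\theta_j/r,
\end{equation}
because $C\theta_j<t_{j+1}$.

For $\epsilon\in\{0,1\}^k$, replace $w_j$ by $w_j'$ whenever $\epsilon_j=1$, keeping all other letters. Let $X^\epsilon$ be the value of $X$ on the resulting sequence. This sequence is again independent with marginals $p$. Indeed, each inserted block is a random word independent of all that precedes it, and the pieces in between end at stopping times. So every $X^\epsilon$ has law $\nu$.

Let $x_j$ be the value of $X$ on the part of the original sequence following $w_j$, and let $y_j=B_{w_j}(x_j)$. For the same reason, $x_j$ has law $\nu$ given $(U_j,w_j,w_j')$, and $y_j$ has law $\nu$ given $U_j$. We have $X^0=V_j(x_j)$. If $s_j\le\theta_j$ for all $j$, then
\begin{equation}\label{composition}
X^\epsilon=g_1^{\epsilon_1}\cdots g_k^{\epsilon_k}(X^0),\qquad g_j=V_j\exp(\xi_j)V_j^{-1}.
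\end{equation}

{\it Step 2. Linearization.}

Write $\xi(x)$ for the vector field on $\T$ defined by $\xi$. It is a trigonometric polynomial of degree at most one. Call the index $j$ \emph{$T$-regular} if
$$\|U_je_{y_j}\|\ge\|U_j\|/T,\qquad\|B_{w_j}e_{x_j}\|\ge\|B_{w_j}\|/T,\qquad|\xi_j(x_j)|\ge\|\xi_j\|/T.$$
As $\nu$ has no atoms, the probability of this tends to one as $T\to\infty$, uniformly in all other parameters. Call $j$ \emph{active} if it is $T$-regular and $|\Gamma(B_{w_j})-\Gamma(B_{w_j'})|\ge c_1t_j$.

Given $\eta>0$, choose first $T$, then $k$, then $T'$ large, and then the $\theta_j$ small. By Markov's inequality and the law of large numbers, the following event has probability at least $1-\eta$: at least $c_1k/4$ indices are active, all indices are $T'$-regular, and $s_j\le\theta_j$ for all $j$. Note that $T$ does not depend on $k$. We work on this event.

Put $a_j=V_j'(x_j)\xi_j(x_j)$. By \eqref{stopping}, $V_j'(x_j)$ is comparable to $r/s_j$, with constants depending only on the degree of regularity of $j$. So \eqref{chart} gives $|a_j|\le C_{T'}r$ for all $j$, and
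$$r/C_T\le|a_j|\le C_Tr\qquad\mbox{for active }j.$$
Moreover, $\|V_j\|\le T'^2\|V_je_{x_j}\|$. For $\tau=O(s_j)$, we thus obtain from \eqref{distortion}
$$V_j(x_j+\tau)=X^0+V_j'(x_j)\tau+O(rs_j),\qquad\exp(\xi_j)(x_j+\tau)=x_j+\tau+\xi_j(x_j)+O(s_j^2).$$
Hence $g_j(x)=x+a_j+O(r\theta_j)$ for $|x-X^0|\le k(C_{T'}+1)r$, with constants depending on $k$ and $T'$. If the $\theta_j$ are small enough, \eqref{composition} yields
$$\Big|X^\epsilon-X^0-\sum_j\epsilon_ja_j\Big|\le r\qquad\mbox{for all }\epsilon.$$

{\it Step 3. Entropy.}

Let $\epsilon$ be uniformly distributed, and condition on everything except the $\epsilon_j$ with active $j$. By the Littlewood-Offord lemma of Erd\H{o}s \cite{Er}, the conditional law of $X^\epsilon$ gives mass at most $C_T/\sqrt k$ to each arc of length $r$. So its entropy at scale $r$ is at least $\log\sqrt k-C_T$. Its variance is at most $C_Tkr^2$, so its entropy at scale $\sqrt k\,r$ is at most $C_T$. Conditional entropy is concave in the measure. Thus, for all small dyadic scales $r$, the entropies of $\nu$ at the scales $r$ and $\sqrt k\,r$ differ by at least $(1-\eta)(\log\sqrt k-C_T)$. Summing over scales, we get
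$$\dim\nu\ge(1-\eta)\big(1-C_T/\log\sqrt k\big).$$
Let $k\to\infty$ and then $\eta\to0$.
\end{proof}

We will need the following form of a dimension bound.

\begin{lemma}\label{Frostman}
Let $E\in\R$ and $0<d<\dim\nu$. There are $C,c>0$ such that
$$\nu\big\{x:\nu([x-\rho,x+\rho])>\rho^d\big\}\le C\rho^c\qquad\mbox{for all }\rho\in(0,1).$$
\end{lemma}

\begin{proof}
Choose $\varepsilon>0$ with $d':=(h_F-2\varepsilon)/(2\gamma+2\varepsilon)>d$. Approximating the bounded functions $dB_a\nu/d\nu$, we find positive Lipschitz functions $\varphi_a$ with
$$\sum_ap(a)\varphi_a=1,\qquad\sum_ap(a)\int\log\varphi_a\,dB_a\nu>h_F-\varepsilon.$$
Let $X_j=B_{\omega_1\ldots\omega_j}^{-1}(X)$, and let $\Omega_l$ be the event that
$$\prod_{j=1}^l\varphi_{\omega_j}(X_{j-1})\ge e^{(h_F-2\varepsilon)l}\quad\mbox{and}\quad\max_{j\le l}\|B_{\omega_1\ldots\omega_j}\|^2\le e^{(2\gamma+\varepsilon)l}.$$
Read backwards, $(\omega_j,X_{j-1})$ is a Feller chain on a compact space with a unique stationary measure. For such a chain, time averages of a continuous function deviate from the mean by more than $\varepsilon$ with exponentially small probability \cite[Section 3]{BQ2}. Together with \eqref{LD}, this gives $\PP(\Omega_l)\ge1-Ce^{-cl}$.

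For fixed $x$, put $x_j=B_{\omega_1\ldots\omega_j}^{-1}(x)$. The product $\prod_{j\le l}\varphi_{\omega_j}(x_{j-1})$ has expectation one. Let $l$ be maximal with $\rho\le e^{-(2\gamma+2\varepsilon)l}$. If $\Omega_l$ occurs and $|X-x|\le\rho$, then $|X_j-x_j|\le e^{-\varepsilon l}$ for $j\le l$, so this product is at least $ce^{(h_F-2\varepsilon)l}$. By Markov's inequality,
$$\PP(\Omega_l,\ |X-x|\le\rho)\le C\rho^{d'}.$$
The set in the lemma can be covered by $C\rho^{-d}$ arcs of length $\rho$. Its measure is therefore at most $C\rho^{d'-d}+Ce^{-cl}$.
\end{proof}

\section{Freezing the Energy}\label{Freezing}

The results so far concern a fixed energy, whereas an eigenvalue depends on the whole potential. In this section, we show that a short central word locates the relevant energies so precisely that they may be treated as fixed.

\medskip

Fix a compact interval $I$ containing $\CalA+[-2,2]$ in its interior. Let $\zeta_k^+,Q_k^+$ belong to the word $\omega_1\ldots\omega_k$, and $\zeta_k^-,Q_k^-$ to the word $\omega_0\omega_{-1}\ldots\omega_{1-k}$. Let $\Theta_{k,k'}$ be a continuous argument of $\zeta_k^+\zeta_{k'}^-$ on $\R$, and put $\Theta_k=\Theta_{k,k}$.

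On $I$ we have $m_w'\ge\max\{c,m_w^2\}$, so the argument of $\zeta_w$ has derivative $2m_w'/(1+m_w^2)\ge c$. Its total increase on $\R$ is $2\pi|w|$. Hence
\begin{equation}\label{winding}
\int_I|g(\Theta_{k,k'}(E))|\,dE\le C(k+k')\|g\|_{L^1(\T)}.
\end{equation}

Let $\sigma_k$ be the mean of the spectral measures of $\delta_0$ and $\delta_1$ for the restriction of $H_\omega$ to $[1-k,k]$. It has at most $2k$ atoms. We allow $k=\infty$, so that $N=\EE\sigma_\infty$. In terms of the Weyl functions $m^\pm$ of the two halves, Schur's formula gives
\begin{equation}\label{Borel}
\int\frac{d\sigma_k(t)}{t-z}=\frac12\,\frac{m^++m^-}{1-m^+m^-}=\frac i2\,\frac{1-Z_k(z)}{1+Z_k(z)},\qquad Z_k:=\zeta_k^+\zeta_k^-.
\end{equation}

For a large integer $n$, put $r=e^{-n}$ and define
$$\Pi_n(\theta)=\frac1{2\pi}\sum_{j\in\Z}(-1)^je^{-r|j|}e^{ij\theta},\qquad\Phi_n(E)=\Pi_n(\Theta_{n^2}(E)).$$
Thus $\Pi_n$ is a Poisson kernel centered at $\pi$, and
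\begin{equation}\label{kernel}
\Pi_n(\theta)\asymp\frac r{r^2+\dist(\theta,\pi)^2},\qquad|\Pi_n'|\le\frac Cr\,\Pi_n.
\end{equation}
We write $\Phi_n(J)=\int_J\Phi_n\,dE$.

\begin{lemma}\label{local}
For $1\le m\le n$ and every interval $J\subset I$,
$$\EE|\Phi_n(J)-\sigma_\infty(J)|+\EE|\sigma_m(J)-\sigma_\infty(J)|\le Ce^{-cm}.$$
\end{lemma}

\begin{proof}
Let $\mu$ be $\sigma_m$ or $\Phi_n\,dE$. The Poisson integral of $\mu$ is $\frac1{2\pi}\Re\frac{1-Z}{1+Z}$, with $Z=Z_m$ or $Z=e^{-r}Z_{n^2}$, respectively. For bounded $\Re z$ and $y=\Im z\in(0,1]$, we have $\Im m_w\ge y\max\{c,|m_w|^2\}$, and so $|Z|\le1-cy$. In particular, $\int(1+t^2)^{-1}d\mu\le C$. By \eqref{contraction} and \eqref{Borel}, the Poisson integrals of $\mu$ and $\sigma_\infty$ at $z$ differ by at most $Ce^{-cm}/y^2$ in mean.

Choose $0\le g_-\le1_J\le g_+\le1$ with Lipschitz constant $1/\eta$, such that $g_+=g_-$ at distance more than $\eta$ from $\partial J$. The Poisson integral of $g_\pm$ at $t+iy$ differs from $g_\pm(t)$ by at most $C\sqrt y\,\eta^{-1}(1+t^2)^{-1}$. Moreover, $\int(g_+-g_-)\,dN\le C\eta^\alpha$. Therefore
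$$\EE|\mu(J)-\sigma_\infty(J)|\le C\big(e^{-cm}/y^2+\sqrt y/\eta+\eta^\alpha\big).$$
Take $y=e^{-cm/4}$ and $\eta=y^{1/4}$.
\end{proof}

We call a quantity \emph{negligible} if it is $O(\exp(-n^c))$ for some $c>0$.

Fix $b\in(0,1)$ and put $m=\lfloor n^b\rfloor$. We refer to $\omega_{1-m}\ldots\omega_m$ as the \emph{central word}. Divide $I$ into $2^{\lfloor n^{0.9b}\rfloor}$ closed intervals of equal length $\delta$, called \emph{cells}. These partitions are nested as $n$ grows. By Lemma \ref{local},
\begin{equation}\label{cells}
\sum_{J}\big(\EE|\Phi_n(J)-\sigma_m(J)|+|\EE\sigma_m(J)-N(J)|\big)\quad\mbox{is negligible},
\end{equation}
where $J$ runs over the cells. The same holds with $\Phi_{n-1}$ in place of $\Phi_n$.

\begin{definition}
A cell $J$ is called occupied if $\sigma_m(J)\ge n^{-5}$. It is called resonant if some $Q_k^\pm$ with $\sqrt n\le k\le n^2$ has a zero within $\sqrt\delta$ of $J$.
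\end{definition}

The occupied cells are determined by the central word, and there are at most $4m$ of them. The other cells have total $\sigma_m$-mass $O(n^{-4})$. If $J$ is not resonant, factoring the polynomials gives
\begin{equation}\label{frozen}
Q_k^\pm(E)/Q_k^\pm(E')=1+O(n^2\sqrt\delta)\qquad(E,E'\in J,\ \sqrt n\le k\le n^2).
\end{equation}

\begin{lemma}\label{nonresonant}
The probability that some occupied cell is resonant is negligible.
\end{lemma}

\begin{proof}
Put $m_0=\lfloor n^{b/4}\rfloor$ and divide $I$ into $2^{\lfloor n^{b/5}\rfloor}$ intervals $J_0$ of equal length $\delta_0$. Call $J_0$ bad if, for some $\sqrt n\le k\le n^2$, the restriction of $H_\omega$ to $[m_0+1,k]$ or to $[1-k,-m_0]$ has an eigenvalue within $\delta_0$ of $J_0$. Since $C^{m_0}\delta^{1/4}=o(\delta_0)$, Lemma \ref{resonance} shows that every resonant cell lies in a bad interval.

The event that $J_0$ is bad is independent of $\sigma_{m_0}$. By Proposition \ref{Wegner} with $\beta=b/20$, its probability is negligible, uniformly in $J_0$. By Lemma \ref{local},
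$$\EE\sum_{J_0\ \mathrm{bad}}\sigma_m(J_0)\le\sum_{J_0}\EE\sigma_{m_0}(J_0)\,\PP(J_0\mbox{ is bad})+C\delta_0^{-1}e^{-cm_0}.$$
This is negligible, and Markov's inequality completes the proof.
\end{proof}

\section{Absolute Continuity Below the Threshold}\label{AC}

In this section, we prove the first half of Theorem \ref{main}. We use the cells of Section \ref{Freezing} with $b=0.9$.

\medskip

Let $K\subset I$ be a set of energies for which Proposition \ref{products}(a), (d) and Lemma \ref{Frostman} hold with the same constants and the same $d\in(\frac12,1)$. By Theorem \ref{dimension}, countably many such sets cover $N$-almost all of $\{\gamma<h\}$. Let $K_n$ be the union of the cells that meet $K$.

\begin{prop}\label{summable}
We have $\int_{K_n}|\EE\Phi_n-\EE\Phi_{n-1}|\,dE=O(n^{-4})$.
\end{prop}

\begin{proof}
Put $D=\Pi_n-\Pi_{n-1}$. By \eqref{contraction} and \eqref{kernel}, replacing $\Phi_n-\Phi_{n-1}$ by $D(\Theta_{n^2})$ causes a negligible error in mean. By \eqref{cells}, the unoccupied cells contribute $O(n^{-4})$. It remains to show that
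\begin{equation}\label{goal}
\sum_{J\cap K\ne\emptyset}\ \int_J\big|\EE\big[1_{\{J\ \mathrm{occupied}\}}D(\Theta_{n^2}(E))\big]\big|\,dE\quad\mbox{is negligible}.
\end{equation}

Fix a cell $J$, an energy $E_*\in J\cap K$, and the central word. In Steps 1 to 3, probabilities are conditional on the central word, and all estimates are uniform in these data. Matrices, $\gamma$ and $\nu$ are taken at $E_*$. Put $\rho=\exp(-n^{0.8})$. We write $\lesssim$ and $\approx$ for inequality and equality up to a factor $\exp(O(n^{0.6}))$.

\smallskip

{\it Step 1. Linearization on one half-line.}

We treat the right half-line and drop the superscript $+$. Let $u=\omega_1\ldots\omega_m$, and let $l$ be minimal with $\|B_u\|^2e^{2\gamma l}\ge\rho/r$. Then $l=n/(2\gamma)+o(n)$. Write the next $l$ letters as $vv'$ with $|v'|=\lfloor l/2\rfloor$, and let $\tilde X$ be the value of $X$ on the remaining letters. Define
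$$a=e^{-2\gamma|v'|},\qquad y=B_{v'}(0),\qquad A=B_{uv}'(y),\qquad t=B_{v'}(\tilde X)-y\in(-\pi,\pi].$$
By \eqref{LD}, \eqref{angle} and Lemma \ref{Frostman}, each of the following fails with negligible probability, for a suitable fixed choice of the implied constants:
\begin{itemize}
\item[(i)] $\|B_{v'}\|\approx\|B_{v'}e_0\|\approx a^{-1/2}$;
\item[(ii)] $\|B_{v'}e_{\tilde X}\|\approx a^{-1/2}$ and $\nu([\tilde X-\rho,\tilde X+\rho])\le\rho^d$;
\item[(iii)] $A\approx\|B_{uv}\|^{-2}\approx r/(\rho a)$;
\item[(iv)] $|Q_{m+k}(E_*)|\ge\|B_u\|\exp(\gamma k-2k^{0.6})$ for all $k\ge l$.
\end{itemize}
Assume (i)--(iv), and let $\Delta(E)\in(-\pi,\pi]$ be the argument of $\zeta_{n^2}(E)/\zeta_{m+l}(E)$. By \eqref{moebius}, $|t|\lesssim a=e^{-n/2+o(n)}$. The argument of $\zeta_{m+l}(E_*)$ is $B_{uv}(y)$. By (iv) and \eqref{increment}, that of $\zeta_{n^2}(E_*)$ is $B_{uv}(y+t)+O(r^2)$. So \eqref{distortion} gives
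$$\Delta(E_*)=At+O(r^{4/3}).$$
Next, by \eqref{increment},
$$e^{i\Delta(E)}-1=\frac{Q_{m+l}(E)}{\overline{Q_{m+l}(E)}}\ \sum_{k=m+l}^{n^2-1}\frac{2i}{Q_k(E)Q_{k+1}(E)}.$$
At $E_*$, the sum of the absolute values of the terms is $\lesssim r/\rho$, by (iv). If $J$ is not resonant, \eqref{frozen} shows that $|\Delta(E)-\Delta(E_*)|\lesssim r\sqrt\delta/\rho$ on $J$. As $\log(1/\delta)$ has order $n^{0.81}$, we conclude that in this case
\begin{equation}\label{linear}
r^{-1}\sup_{E\in J}|\Delta(E)-At|\quad\mbox{is negligible}.
\end{equation}

{\it Step 2. Averaging over the scaling factor.}

Condition on $v'$. Let $\tau$ be the distribution of $t$ restricted to the event that (i) and (ii) hold, and let $\chi$ be the indicator of (iii). Note that $\tau$ depends on $v'$ but not on $v$. It is supported in $|t|\lesssim a$. As $B_{v'}^{-1}$ has Lipschitz constant $\|B_{v'}\|^2$, every interval $Y$ satisfies
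\begin{equation}\label{tau}
\tau(Y)\lesssim\rho^d\Big(1+\frac{|Y|}{a\rho}\Big).
\end{equation}
We claim that
\begin{equation}\label{average}
\EE\big[\chi\,|\hat\tau(jA)|^2\big]\lesssim\rho^d\Big(1+\frac1{r|j|}\Big)\qquad\mbox{for }0<r|j|\le n.
\end{equation}

We have $A^{i\beta}=\|B_ve_y\|^{-2i\beta}f(B_v(y))$, where $f=(B_u')^{i\beta}$ has Lipschitz constant at most $|\beta|C^m$. Since $|v|\ge cn$ and $m=o(n)$, Proposition \ref{products}(d) gives $|\EE A^{i\beta}|\le C\beta^2e^{-cn}$ for $|\beta|\ge C$. By Esseen's concentration inequality, $\log A$ lies in any given interval of length $\rho^3$ with probability at most
$$C\rho^3\int_{|\beta|\le\rho^{-3}}|\EE A^{i\beta}|\,d\beta\le C\rho^3.$$
In the range (iii), changing $\log A$ by $\rho^3$ changes $\hat\tau(jA)$ by $\lesssim\rho^2$. Put $\Xi=r|j|/(\rho a)$. Then, for some $\Xi'\approx\Xi$,
$$\EE\big[\chi\,|\hat\tau(jA)|^2\big]\lesssim\rho^2+\frac1{\Xi'}\int_{-\Xi'}^{\Xi'}|\hat\tau(\xi)|^2\,d\xi\lesssim\rho^2+\sup_{|Y|=1/\Xi'}\tau(Y).$$
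The last inequality follows from Plancherel's theorem applied to $\tau*1_{[0,1/\Xi']}$. Now \eqref{tau} gives \eqref{average}.

\smallskip

{\it Step 3. Convolution of the two half-lines.}

We restore the superscripts $\pm$. The two half-lines are independent. Define
$$g(\theta)=\chi^+\chi^-\iint D(\theta+A^+t^++A^-t^-)\,d\tau^+(t^+)\,d\tau^-(t^-).$$
The Fourier coefficients of $D$ satisfy $|\hat D(j)|\le Cr|j|e^{-r|j|}$. We use \eqref{average} for $r|j|\le n$ and $|\hat\tau^\pm|\le1$ otherwise. Parseval's identity gives
$$\EE\|g\|_{L^2(\T)}^2\lesssim\rho^{2d}\sum_j(1+r|j|)^2e^{-2r|j|}+\sum_{r|j|>n}(rj)^2e^{-2r|j|}\lesssim\rho^{2d}/r.$$
The shifts $A^\pm t^\pm$ which occur are bounded by some $R\approx r/\rho$. By \eqref{kernel}, the integral of $|g|$ over $\dist(\theta,\pi)>4R$ is at most $Cr/R$. On the remaining arc we use the Cauchy-Schwarz inequality. Thus
\begin{equation}\label{gain}
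\EE\|g\|_{L^1(\T)}\lesssim\rho+\big(R\rho^{2d}/r\big)^{1/2}\lesssim\rho^{d-1/2}.
\end{equation}
This is negligible because $d>1/2$.

\smallskip

{\it Step 4. Summation over cells.}

Let $\Theta^0=\Theta_{m+l^+,m+l^-}$. Put $\Psi(E)=D(\Theta^0(E)+A^+t^++A^-t^-)$ if (i)--(iii) hold on both sides, and $\Psi=0$ otherwise. The average of $\Psi(E)$ over $\tilde X^\pm$ is $g(\Theta^0(E))$. By \eqref{winding} and \eqref{gain}, $\int_J|\EE\Psi|\,dE$ is negligible for each central word.

We have $\Theta_{n^2}=\Theta^0+\Delta^++\Delta^-$ modulo $2\pi$. If $J$ is not resonant and (i)--(iv) hold on both sides, then $\int_J|D(\Theta_{n^2})-\Psi|\,dE$ is negligible by \eqref{linear}, \eqref{kernel} and \eqref{winding}. In all cases it is at most $Cn^2$, by \eqref{winding}. Now sum over the at most $4m$ occupied cells, average over the central word, and use Lemma \ref{nonresonant}. This proves \eqref{goal}.
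\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, first part]
It suffices to show that $N(S)=0$ for every compact Lebesgue null set $S\subset\overline K$. Let $S_n$ be the union of the cells meeting both $S$ and $K$. Then $S\subset S_n$, $|S_n|\to0$, and $S_n\subset K_j$ for $j\le n$. By \eqref{cells} and Proposition \ref{summable}, for fixed $n_0$,
$$N(S)\le\int_{S_n}\EE\Phi_n\,dE+o(1)\le\int_{S_n}\EE\Phi_{n_0}\,dE+C\sum_{j>n_0}j^{-4}+o(1).$$
The function $\Phi_{n_0}$ is bounded. Letting $n\to\infty$ and then $n_0\to\infty$, we get $N(S)=0$.
\end{proof}

\section{Singularity at and Above the Threshold}\label{Singular}

In this section, we finish the proof of Theorem \ref{main}. To include the critical set $\{\gamma=h\}$, we combine the counting argument from the introduction with Gaussian fluctuations. This way of treating a borderline case is familiar from the study of harmonic measure \cite{PUZ}.

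\begin{proof}[Proof of Theorem \ref{main}, second part]
By Proposition \ref{products}(b), the set $I\cap\{\gamma\ge h\}$ is a countable union of sets $K$ on which the constants of Proposition \ref{products}(a) are uniform and, for some $c>0$,
$$\PP\big(\log|Q_w(E)|+\log p(w)\ge3\sqrt l\big)\ge c\qquad(E\in K,\ |w|=l\ge1/c).$$
Fix such a set. We use the cells with $b=0.4$ and put $l=\lfloor n^{0.9}\rfloor$. Note that $m=o(\sqrt l)$.

By Chebyshev's inequality, $\lceil-l^{-1/2}\log p(w)\rceil$ takes one of boundedly many values with probability at least $1-c/2$. Hence there is $c_2>0$ such that for each $E_*\in K$, some positive integer $j\le C\sqrt l$ satisfies
\begin{equation}\label{lucky}
\PP\big(p(w)\ge e^{-j\sqrt l}\ \mbox{ and }\ |Q_w(E_*)|\ge e^{(j+2)\sqrt l}\big)\ge c_2.
\end{equation}

Let $w^\pm$ be the words of length $l$ that follow the central word on the two sides, read outwards. Put $R_j=e^{-(2j+2)\sqrt l}$. Let $U_n$ be the union of the sets
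$$\{E\in I:\dist(\Theta_{m+l}(E),\pi)\le2R_j\}$$
over all $j\le C\sqrt l$, all central words, and all $w^\pm$ with $p(w^\pm)\ge e^{-j\sqrt l}$. It is a deterministic union of at most $C^l$ intervals. By \eqref{winding},
$$|U_n|\le\sum_j|\CalA|^{2m}e^{2j\sqrt l}\cdot CnR_j\longrightarrow0.$$

Let $J$ be a cell containing some $E_*\in K$, and choose $j$ as in \eqref{lucky}. Given the central word, the event in \eqref{lucky} occurs for both $w^+$ and $w^-$ with probability at least $c_2^2$. Apply \eqref{angle} to $w^\pm$ and \eqref{negative} to the letters beyond $w^\pm$. Outside an event of negligible conditional probability, this gives
$$|Q_k^\pm(E_*)|\ge C^{-m}e^{-2m}\|B_{w^\pm}\|\ge C^{-m}e^{-2m}|Q_{w^\pm}(E_*)|\qquad(m+l\le k\le n^2).$$
Suppose that all of this holds and that $J$ is not resonant. By \eqref{increment} and \eqref{frozen}, $\Theta_{n^2}$ and $\Theta_{m+l}$ then differ by at most $R_j$ on $J$, modulo $2\pi$. On $J\setminus U_n$ we therefore have $\dist(\Theta_{n^2},\pi)\ge R_j$, and so $\Phi_n\le Cr/R_j^2\le e^{-n/2}$.

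Let $Y$ be an open interval and let $Y_n$ be the union of the cells meeting $K\cap Y$. We sum over the occupied cells in $Y_n$, using \eqref{cells} and Lemma \ref{nonresonant}. Since $\sigma_m$ depends only on the central word, we obtain
$$\EE\Phi_n(U_n\cap Y_n)\ge c_2^2N(Y_n)-o(1)\ge c_2^2N(\overline K\cap Y)-o(1).$$
The set $U_n\cap Y_n$ consists of $e^{o(n)}$ intervals. So Lemma \ref{local}, used with $m=n$, shows that the left side is $N(U_n\cap Y_n)+o(1)$. As $|U_n|\to0$, the absolutely continuous part of $N$ contributes $o(1)$. Hence the singular part $N_s$ satisfies
$$N_s(Y)\ge c_2^2N(\overline K\cap Y)$$
for every open interval $Y$. Thus the restriction of $N$ to $\overline K$ is at most $c_2^{-2}N_s$, and so it is singular.
\end{proof}

\section{Application to the Anderson-Bernoulli Model}\label{Application}

In this section, we locate the threshold roughly for $\CalA=\{-\lambda,\lambda\}$ and $p=(\frac12,\frac12)$. Here $h=\log2$, and the support of $N$ is $[-2,2]+\{-\lambda,\lambda\}$.

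\begin{proof}[Proof of Theorem \ref{Bernoulli}]
(a) Suppose $\kappa:=\frac{15}4-\lambda^2-\frac35E^2>0$. Then $|E|<5/2$, so the quadratic form
$$q(x,y)=x^2-\tfrac25Exy+\big(\tfrac14+\tfrac\kappa2\big)y^2$$
is positive definite. A direct calculation gives
$$\EE\,q\big((E-\omega_0)x-y,\,x\big)=4q(x,y)-\tfrac\kappa2x^2-2\kappa y^2\le(4-\varepsilon)q(x,y)$$
for some $\varepsilon>0$. Iterating and using Jensen's inequality, we find $2\gamma(E)<\log4$. So Theorem \ref{main} applies. For $\lambda\le0.43$ and $|E|\le2+\lambda$, we have $\frac35E^2+\lambda^2<3.73$.

\smallskip

(b) By symmetry, it suffices to consider $E=2+\lambda$. Then $v_k=E-\omega_k$ equals $2$ or $2+2\lambda\ge4$. For the solution of $H_\omega u=Eu$ with $u(0)=0$ and $u(1)=1$, the ratios $x_k=u(k+1)/u(k)$ satisfy $x_k=v_k-1/x_{k-1}$. By induction $x_k\ge1$, and hence $x_k\ge v_k-1/(v_{k-1}-1)$. For the four equally likely values of $(v_k,v_{k-1})$, this lower bound is at least $1$, $5/3$, $3$ and $11/3$, respectively. Thus
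$$\gamma(E)\ge\tfrac14\log\tfrac{55}3>\log2.$$
By continuity, $\gamma>h$ near $E$, and $N$ is singular there by Theorem \ref{main}.

\smallskip

For $1\le\lambda<\sqrt{15}/2$, both $0$ and $2+\lambda$ lie in the support of $N$, and $N$ has no atoms. The last assertion therefore follows from (a) and (b).
\end{proof}

\end{document}
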